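# Boundary Value Problems for Quasilinear Singular SPDEs in the Full Subcritical Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global solutions of the quasilinear generalised KPZ equation on a smooth bounded domain, with Dirichlet, Neumann or nonlinear oblique boundary conditions and Hölder continuous initial data of any size. The forcing is a Gaussian noise of regularity just below $\alpha-2$, where $\alpha$ is any subcritical exponent above the threshold for variance blow-up. For space-time noise in two or more space dimensions this allows every $\alpha\in(0,1]$. Two deterministic counterterms suffice, and neither depends on the domain. The first is the whole-space counterterm, a function of the solution. The second acts on the boundary, is a function of the solution and the normal, and is absent in the Dirichlet case. It is the flux of a half-space boundary layer with frozen coefficients.

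## 1 Introduction

This paper concerns the equation
$$
\partial_tu-a(u):\nabla^2u-\nabla u\cdot b(u)\nabla u=\sigma(u)\xi\quad\text{in }(0,T]\times D,\qquad u(0)=u_0, \tag{1.1}
$$
on a bounded smooth domain $D\subset\mathbb R^d$ with outer normal $n$. On $\partial D$ we impose one of the conditions
$$
\text{(D)}\quad u=g,\qquad\qquad \text{(O)}\quad \nu(u,n)\cdot\nabla u=0 .
$$
The unknown is scalar. The symmetric matrices $a,b$, the function $\sigma$ and the vector $\nu$ are smooth and bounded together with all their derivatives. The matrix $a$ is uniformly positive definite, and $\nu(u,n)\cdot n=1$. Thus (O) contains both the Neumann condition and the no-flux condition $n\cdot a(u)\nabla u=0$.

If $\xi$ has regularity just below $\alpha-2$ with $\alpha\le1$, then $u$ has regularity just below $\alpha$, and the products in (1.1) must be renormalised. A boundary creates a second divergence. At distance $s$ from $\partial D$, the mean of a term of order $k$ in the noise differs from its bulk value by about $s^{k\alpha-2}$. This is not integrable once $k\alpha\le1$, and the number of such terms is unbounded as $\alpha\downarrow0$. In the quasilinear problem their profile also depends on the unknown, through $a(u)$ and $\nu(u,n)$.

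Quasilinear singular SPDEs were first solved for $\alpha>2/3$ in [OW, BDH, FG]. The rough path method of [OW] was extended to initial value problems in [RS]. A general framework was given in [GH1], and local counterterms for space-time white noise were found in [Ge, BGN]. The full subcritical regime is treated in [BHK] and, by means of multi-indices, in [OSSW, LOTT]. All of these works are set on the torus or the whole space.

For semilinear equations with flat boundaries, Gerencsér and Hairer [GH2] developed the analytic theory and found a finite boundary counterterm for the KPZ equation; see also [HP]. In [GH3] they found divergent boundary counterterms for the parabolic Anderson and $\Phi^4_3$ models on a cube. The stochastic estimates in these papers are carried out equation by equation. Linear Anderson operators on general domains are constructed in [MZ].

Global existence in the full subcritical regime was recently proved for semilinear periodic equations: in [ES] for the generalised parabolic Anderson model, and in [SS] for the generalised KPZ equation on the circle. For the quasilinear equation on the circle with space-time white noise, see [BGN].

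To our knowledge, there has been no solution theory for a quasilinear singular SPDE with a spatial boundary. Theorem 1 provides one, globally in time, on curved domains, and for all exponents in (2.1). Writing $\xi^\varepsilon$ for the mollified noise, we subtract a function $h^\varepsilon(u)$ from $\sigma(u)\xi^\varepsilon$ and replace (O) by $\nu(u,n)\cdot\nabla u=-H^\varepsilon(u,n)$. The solutions then converge uniformly, in probability. Space-time white noise for $d=1$ and spatial white noise for $d=2,3$ are included. The boundary renormalisation to all orders appears to be new for constant $a$ as well.

**Our approach:** We write $u=\phi+\psi$. The background $\phi$ is smooth on a scale $r$, and the corrector $\psi$ solves an equation with a mass of size $r^{-2}$. The mass is averaged over the recent past, so that $\phi$ solves a delay equation with smooth forcing.

We expand $\psi$ in powers of the noise and estimate the coefficients by following them as $r$ increases. Near $\partial D$, the mean produced at each scale is compared with a half-space layer. These estimates are proved only for deterministic $\phi$, and with a loss $\varepsilon^{-\kappa}$. Allowing this loss lets us obtain all derivatives, including those with respect to the shape of the domain, by interpolation. The loss is removed when the expansion is resummed.

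**Relation to existing methods:** Renormalisation group methods for singular SPDEs are due to Kupiainen [Ku] and Duch [Du]; see [CF] for the generalised KPZ equation. Our flow equation and the induction on the order are of the type introduced in [Du], and the mass plays the role of the infrared regulator of [We].

Families of frozen-coefficient solutions are basic to [OW]. In [RS] such a family is evaluated along a variable coefficient to give an ansatz for an initial layer, whose error is then corrected classically. We use this device at the lateral boundary in Step 8 of Section 3. Bounding the solution by comparison with solutions built on spatially constant profiles is the idea of [ES]. The notation $\prec$ is modelled on [EKY].

### 1.1 Notation

We write $z=(t,x)$ and $|z|=\max(|t|^{1/2},|x|)$, with balls $B(z,R)$. Hölder norms and degrees of multi-indices are parabolic. The supremum norm is $\|\cdot\|$, and $s(x)=\operatorname{dist}(x,\partial D)$.

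Implicit constants, and the small constant $c_0$, may depend on $d$, the coefficients, the exponents, the constants in Definition 1, and the orders of expansion and differentiation. In Sections 4 and 5 they may also depend on $D$ and $T$. They do not depend on the regularisation $\varepsilon$, the scale $r$, the point $z$ or the background.

For a random variable $Y$ and a number $A$, we write $Y\prec A$ if
$$
\|Y\|_{L^p(\mathbb P)}\le C_{p,\kappa}(\varepsilon r)^{-\kappa}A\qquad\text{for all }p<\infty,\ \kappa>0 .
$$
We call $Y$ *negligible* if $Y\prec(\varepsilon r)^m$ for every $m$.

## 2 Setting and outline of the argument

We first introduce the noise, the linear theory and the corrector. The results are stated in Section 2.4.

### 2.1 The noise

Let $W$ be white noise on $E$. Either $E=\mathbb R^{1+d}$ and $\mathfrak d=d+2$, or $E=\mathbb R^d$ and $\mathfrak d=d\ge2$. Functions on $E$ are viewed as functions of $z$ through the projection $\pi:\mathbb R^{1+d}\to E$. We assume
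$$
\max(0,1-\mathfrak d/4)<\alpha\le1 . \tag{2.1}
$$
The bound $\alpha>0$ is subcriticality. At $\alpha=1-\mathfrak d/4$ the variance of the quadratic terms diverges, already on the torus; see [Ha].

**Definition 1** (Admissible noises). For $\varepsilon\in[0,\frac12]$, an *$(\alpha,\varepsilon)$-noise* is a sum $\xi=\sum_\ell\xi_\ell$ over dyadic $\ell\in[\varepsilon,1]$, where $\xi_\ell=K_\ell*W$. The kernels are smooth, even in $x$, supported in $B(0,C\ell)$, and satisfy
$$
|\partial^jK_\ell|\le C_j\,\ell^{\alpha-2-\mathfrak d/2-|j|},\qquad \int_E K_\ell=0\ \text{ if }\ell<1 .
$$

White noise has this form with $\alpha=2-\mathfrak d/2$ and $\varepsilon=0$, as one sees by telescoping an approximate identity. Multiplying its pieces by a power of $\ell$ gives examples for every $\alpha$.

A *mollifier* is a function $\varrho\in C_c^\infty(E)$ of integral one that is even in $x$. For an $(\alpha,0)$-noise we set $\xi^\varepsilon=\varrho_\varepsilon*\xi$, where $\varrho_\varepsilon$ is the rescaling to size $\varepsilon$. This is an $(\alpha,\varepsilon)$-noise. Indeed, for $\ell<\varepsilon$ the cancellation gives
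$$
|\partial^j(\varrho_\varepsilon*K_\ell)|\lesssim\ell^{\alpha-1+\mathfrak d/2}\varepsilon^{-\mathfrak d-1-|j|},
$$
so these pieces can be merged into one piece at scale $\varepsilon$.

For $\ell\ge\varepsilon$, mollification changes $K_\ell$ by the relative amount $\varepsilon/\ell$. Consequently, if $\varepsilon'\le\varepsilon$ and $\xi^{\varepsilon'}$ is defined with a possibly different mollifier, then
$$
\xi^{\varepsilon'}+\theta\,\varepsilon^{-\kappa_0}(\xi^\varepsilon-\xi^{\varepsilon'})\quad\text{is an }(\alpha-\kappa_0,\varepsilon')\text{-noise for }|\theta|\le1 . \tag{2.2}
$$
We fix $\kappa_0>0$ so small that replacing $\alpha$ by $\alpha-\kappa_0$ preserves (2.1) and the integer parts of $1/\alpha$ and $2/\alpha$.

### 2.2 Norms and linear tools

Let $\mathcal N(u)$ be the left-hand side of (1.1). In case (D) put $\mathcal B(u)=u$ and $\iota=0$. In case (O) put $\mathcal B(u)=\nu(u,n)\cdot\nabla u$, $\iota=1$ and $g=0$. The linearisations of $\mathcal N$ and $\mathcal B$ at a function $\phi$ are denoted by $\mathcal L$ and $B$.

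*Domains:* We work on $Q=I\times D$, where $I=(0,T]$ or $I=(-\infty,T]$ with $T\ge1$, and $D$ may be unbounded. Initial conditions are omitted when $I$ is unbounded.

Fix an integer $N\ge2$. Let $R(D)$ be the supremum of those $R$ with the following property: in each ball of radius $R$ centred on $\partial D$, the domain is, after a rigid motion, the subgraph of a function $f$ with $|\nabla^jf|\le R^{1-j}$ for $1\le j\le N+3$.

*Norms:* Fix $\beta\in(0,\frac12]$. For $r\in(0,1]$ put
$$
\hat r=\min(r,\sqrt t),\qquad w=(\hat r/r)^\beta ,
$$
with $\hat r=r$ if $I$ is unbounded. Let $|f|_{N,z}$ be the $C^{N+1/2}$-norm of $f$ on the part of $B(z,\hat r/2)$ where $f$ is defined, computed after dilation by $1/\hat r$. We set
$$
[\phi]_r=\sup_zw^{-1}|\phi-\phi(z)|_{N,z},\qquad \|\phi\|_r=\|\phi\|+[\phi]_r ,
$$
and call the resulting space $X^N_r$. Its elements are $\beta$-Hölder continuous up to $t=0$. For interior data $F$ and boundary data $J$ we set
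$$
\langle F,J\rangle_z=w^{-1}\big(\hat r^2|F|_{N-2,z}+\hat r^\iota|J|_{N-\iota,z}\big).
$$
We take $N=2$ unless stated otherwise.

**Definition 2** (Configurations). Fix an $(\alpha,\varepsilon)$-noise with $\varepsilon>0$. A *configuration* is a deterministic triple $(Q,\phi,\vartheta)$, where $\phi\in X^N_r$ and $\vartheta=(\vartheta_\ell)$ is a real sequence. Its noise is $\xi[\vartheta]=\sum_\ell(1+\vartheta_\ell)\xi_\ell$. Its *size at scale $r$* is
$$
[\phi]_r+r/R(D)+|\vartheta|_r,\qquad |\vartheta|_r=\sum_\ell|\vartheta_\ell|(r/\ell)^{2-\alpha}.
$$

The size at a scale $\rho\le r$ is at most $C(\rho/r)^\beta$ times the size at scale $r$. The parameter $\vartheta$ is needed only to close an induction.

*The delayed mass:* Fix a nonzero smooth $\mathsf p\ge0$, radial in $x$ and supported in $\{1<t<2,\ |x|<1\}$. For a small constant $\eta$, put $\mathsf p_r(t,x)=\mathsf p\big(t/(\eta r)^2,x/(\eta r)\big)$ and
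$$
P_rv(z)=\frac{\int_Q\mathsf p_r(z-z')v(z')\,dz'}{\int_{\mathbb R\times D}\mathsf p_r(z-z')\,dz'},\qquad M_r=r^{-2}P_r,\qquad \dot M_r=r\partial_rM_r .
$$
The function $P_rv$ is smooth on the scale $r$. At time $t$ it depends only on the values of $v$ before time $t-\eta^2r^2$.

**Lemma 1** (The linear problem). *There is $\eta>0$, independent of $\beta$ and $N$, and there is $\delta_0>0$, such that the following holds for configurations of size at most $\delta_0$ at scale $r$.*

*i) For data of polynomial growth, the problem*
$$
(\mathcal L+M_r)v=F,\qquad Bv=J,\qquad v(0)=0
$$
*has a unique solution $v=G_r(F,J)$ of polynomial growth. It depends causally on the data, and*
$$
w^{-1}|v|_{N,z}\lesssim\sup_{z'}e^{-c_0|z-z'|/r}\langle F,J\rangle_{z'} . \tag{2.3}
$$

*ii) Let $G^0_r$ be the solution operator with $M_r$ replaced by $r^{-2}$. Then $G_r=(1+S_r)G^0_r$, where $S_r$ is integration against signed measures of uniformly bounded mass. Moreover $G^0_r(F,0)=\Gamma F$ for a kernel satisfying, with $\tau=t-t'>0$,*
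$$
0\le\Gamma(z,z')\lesssim\tau^{-d/2}\exp\big(-c_0|x-x'|^2/\tau-c_0\tau/r^2\big). \tag{2.4}
$$

*iii) Let $v$ be bounded, with $(\mathcal L+r^{-2})v=F$ and $|v(0)|\le1$. Assume $|Bv|\le1$ in case (D), and $|Bv|\le w/\hat r$ in case (O). Then $\|v\|\lesssim1+\|\Gamma|F|\|$.*

We abbreviate $G_rF=G_r(F,0)$. Lemmas 1–3 are proved in Appendix A.

### 2.3 The corrector and its expansion

Given counterterms $h_k$ and $H_k$ for $k\ge2$, and a coupling $\lambda$, the *corrector problem* is
$$
\begin{aligned}
\mathcal N(\phi+\psi)-\mathcal N(\phi)+M_r\psi&=\lambda\sigma(\phi+\psi)\xi[\vartheta]-\textstyle\sum_k\lambda^kh_k(\phi+\psi),\\
\mathcal B(\phi+\psi)-\mathcal B(\phi)&=-\textstyle\sum_k\lambda^kH_k(\phi+\psi,n),\qquad \psi(0)=0 .
\end{aligned}\tag{2.5}
$$
By Lemma 1 it has a unique formal solution $\sum_{k\ge1}\lambda^k\psi^k_r$, given by
$$
\psi^1_r=G_r(\sigma(\phi)\xi[\vartheta]),\qquad \psi_r^k=G_r\big(F_k-h_k(\phi),\,J_k-H_k(\phi,n)\big). \tag{2.6}
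$$
Here $(F_k,J_k)$ is a finite sum of derivatives at $\phi$ of the maps $(\mathcal N,\mathcal B)$, $\sigma\xi[\vartheta]$ and $(h_j,H_j)$ with $j<k$, evaluated on $\psi^1_r,\dots,\psi^{k-1}_r$.

**Definition 3** (Counterterms). Take $I=(-\infty,T]$, $\phi\equiv c$ and $\vartheta=0$. Recursively in $k\ge2$, we determine $h_k(c)$ for $k\alpha\le2$ by
$$
\mathbb E\psi^k_1=0\qquad\text{for }D=\mathbb R^d .
$$
In case (O), we determine $H_k(c,n)$ for $k\alpha\le1$ by
$$
\int_0^\infty\mathbb E(P_1\psi^k_1)(t,-sn)\,ds=0\qquad\text{for }D=\{x\cdot n<0\}.
$$
All other counterterms are zero.

Proposition 1 will show that this definition makes sense and that, for all $m$,
$$
\partial_c^mh_k\prec\varepsilon^{k\alpha-2},\qquad\partial_{c,n}^mH_k\prec\varepsilon^{k\alpha-1}. \tag{2.7}
$$

An *expression* is a function built in finitely many steps like those in (2.6). In each step, $G_r$ is applied to a derivative at $\phi$ of one of the maps listed there, evaluated on earlier expressions or on given *directions* $\chi_i\in X^2_r$. We also allow sums and the operators $P_r$ and $G_r\dot M_r$.

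The *order* of an expression counts each noise once and each $h_j$ or $H_j$ $j$ times. Since
$$
\partial_\phi G_r[\chi]=-G_r\,(\mathcal N,\mathcal B)''(\phi)[\chi,G_r\,\cdot\,],
$$
the $\phi$-derivatives of an expression are expressions of the same order.

**Lemma 2** (Rough bounds and locality). *Let $Z$ be an expression of order $k$ whose counterterms satisfy (2.7).*

*i) We have*
$$
\sup w^{-1}|Z|_{2,z'}\prec r^{k\alpha}(1+r/\varepsilon)^{3k}. \tag{2.8}
$$
*The supremum is over $z'\in B(z,r)$, over all $\phi$ for which the size is at most $\delta_0$, and over all directions with $\|\chi_i\|_r\le1$.*

*ii) Suppose that $Q$, $\phi$ or the $\chi_i$ are changed outside $B(z,Rr)$ within these constraints, or that the noise is smoothly cut off there. Then $Z(z)$ changes by at most $e^{-c_0R}$ times a random variable that obeys the bound (2.8) and does not depend on $\phi$ or the $\chi_i$.*

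The exponent in (2.8) does not grow under differentiation. This gives the next lemma.

**Lemma 3** (Derivatives by interpolation). *Suppose in addition that $Z$ contains no directions, and that $Z(z)\prec r^{k\alpha}$ for all configurations of size at most some $\delta\le\delta_0$.*

*i) At configurations of size at most $\delta/2$, the same bound holds for all derivatives of $Z(z)$ in $(\phi,\vartheta)$ along deterministic directions of norm at most one. The smallness of $|\vartheta|_r$ may be replaced by boundedness.*

*ii) Take $I=(-\infty,T]$, $\phi\equiv c$, $\vartheta=0$ and $D=O\{x_d<f(x')\}$. Here $O$ is orthogonal, $f(0)=0$, and the norm $\sum_{j=1}^5r^{j-1}\|\nabla^jf\|$ is small. Then all derivatives of $\mathbb EZ(t,-sOe_d)$ in $(c,O,f)$ are $\prec r^{k\alpha}$, uniformly in $s\ge0$.*

### 2.4 Statement and discussion of the results

By a *solution* of a nonlinear problem we mean a classical solution that lies in $X^2_1$ for some $\beta>0$. On bounded domains this class satisfies the comparison principle; see Step 1 of the proof of Lemma 1. In particular solutions are unique. Stepping forward in time, one sees that solutions of (2.5) are also unique and depend causally on $\phi$.

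**Theorem 1** (The boundary value problem). *Let $\xi$ be an $(\alpha,0)$-noise with $\alpha$ as in (2.1), and fix a mollifier. Let $h^\varepsilon=\sum_kh_k$ and $H^\varepsilon=\sum_kH_k$ be the counterterms of Definition 3 for $\xi^\varepsilon$.*

*Let $D$ be bounded and smooth, let $T\ge1$, and let $u_0$ be Hölder continuous on $\bar D$. In case (D), let $g$ be smooth on $[0,T]\times\partial D$ with $g(0)=u_0$ on $\partial D$.*

*i) (Global convergence) Almost surely, the problem*
$$
\mathcal N(u^\varepsilon)=\sigma(u^\varepsilon)\xi^\varepsilon-h^\varepsilon(u^\varepsilon),\qquad\mathcal B(u^\varepsilon)=g-H^\varepsilon(u^\varepsilon,n),\qquad u^\varepsilon(0)=u_0 \tag{2.9}
$$
*has a unique solution on $[0,T]\times\bar D$. As $\varepsilon\to0$, it converges in probability in $C([0,T]\times\bar D)$. The limit does not depend on the mollifier.*

*ii) (Short-time expansion) Let $\phi_0$ solve $\mathcal N(\phi_0)=0$, $\mathcal B(\phi_0)=g$, $\phi_0(0)=u_0$. Let $Y^\varepsilon$ solve the problem linearised at $\phi_0$,*
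$$
\mathcal LY^\varepsilon=\sigma(\phi_0)\xi^\varepsilon,\qquad BY^\varepsilon=0,\qquad Y^\varepsilon(0)=0 .
$$
*Then for every $\alpha'<\alpha$ there is $C$ such that*
$$
\lim_{t_0\to0}\ \inf_\varepsilon\ \mathbb P\Big(|u^\varepsilon-\phi_0-Y^\varepsilon|\le Ct^{\alpha'}\text{ on }(0,t_0]\times D\Big)=1 .
$$

Part ii) shows that the counterterms leave the leading response to the noise intact, since the natural size of $Y^\varepsilon$ is $t^{\alpha/2}$.

**Remark 1** (The boundary counterterm). Neither counterterm depends on $D$, $T$, $u_0$ or $g$. In particular, curvature needs no renormalisation. We have $H^\varepsilon=0$ in case (D), and also when $\alpha>\frac12$.

For spatial white noise in $d=3$, with scalar $a$, $b=0$ and $\nu=n$, a formal image-charge computation gives the leading term $\frac{|\log\varepsilon|}{8\pi}(\sigma/a)(\sigma/a)'$ for $H^\varepsilon$. We do not use this formula. For $a=1$ and $\sigma(u)=u$ it agrees with the counterterm found in [GH3].

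Theorem 1 rests on two propositions. The first contains the renormalisation and is proved in Section 3.

**Proposition 1** (Stochastic estimates). *For every $(\alpha,\varepsilon)$-noise with $\varepsilon>0$, Definition 3 determines unique smooth counterterms, and they satisfy (2.7). For every $k\ge1$ there is $\delta_k>0$ such that*
$$
\psi^k_r(z)\prec r^{k\alpha} \tag{2.10}
$$
*for all $r\le1$ and all configurations of size at most $\delta_k$ at scale $r$.*

The second proposition, proved in Section 4, concerns the true solution $\psi_r(\phi)$ of (2.5) with $\lambda=1$, $\vartheta=0$ and noise $\xi^\varepsilon$. Here $Q=(0,T]\times D$ with $D$ bounded and smooth, and $N=2d+10$. For a deterministic function $\phi_0$, put
$$
\mathcal A_r=\big\{\phi\in X^N_r:\ \phi=\phi_0\text{ for }t\le\eta^2r^2,\quad[\phi]_r<r^{\beta/2},\quad\|\phi\|<r^{-2}\big\}.
$$
This is an open convex subset of an affine space. We write $\|\cdot\|_{C^j}$ for the $C^j$-norm of maps $\mathcal A_r\to L^\infty(Q)$.

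**Proposition 2** (Resummation). *Let $\beta\le\alpha'<\alpha$. There are constants $L,A,C$ with the following property. Let all scales lie in $L^{-\mathbb N}$, and assume that $\phi_0\in\mathcal A_r$ for all $r\le r_0$.*

*i) (Existence) For each $\varepsilon$ there is an event of probability at least $1-Cr_0$ on which, for all $r\le r_0$, the map $\psi_r$ is defined on $\mathcal A_r$ and*
$$
\|\psi_r\|_{C^1}\le r^{\alpha'},\qquad\|\psi_r(\phi_0)-\psi^1_r(\phi_0)\|\le r^{2\alpha'} . \tag{2.11}
$$

*ii) (Stability) Let $\psi_r'$ belong to $\varepsilon'\le\varepsilon$ and a second mollifier. Let $r_1$ be the smallest scale with $r_1^A\ge\varepsilon$. On the intersection of the two events, up to a set of probability $Cr_1$,*
$$
\|\psi_r-\psi'_r\|_{C^0}\le3r_1\qquad\text{for }r_1\le r\le r_0 .
$$

## 3 Proof of Proposition 1: Renormalisation in the bulk and at the boundary

We argue by induction on $k$. Once (2.7) is known up to order $k$, the rough bound (2.8) gives (2.10) if $r\le\varepsilon$, or if $\varepsilon$ is bounded away from zero. In proving (2.10) we therefore assume that $\varepsilon\le r$ and that $\varepsilon$ is small.

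Put $\Lambda=\log^2\varepsilon$. Then $\Lambda\prec1$, and changes at distance $\Lambda r$ are negligible by Lemma 2. Put $\gamma=\min(2,\mathfrak d/2)$, so that (2.1) gives $2-\gamma<2\alpha$.

**Step 1:** *(Averaging)* Let $Y$ be a centred field with $Y(z)\prec1$. Suppose that $Y(z)$ depends only on $W$ in $B(\pi z,\ell)$, where $\ell\ge\varepsilon$. We claim that
$$
G_rY(z)\prec r^2\min(1,\ell/r)^\gamma . \tag{3.1}
$$

By Lemma 1 ii) it suffices to estimate $\Gamma Y$. The case $\ell\ge r$ is Minkowski's inequality. Otherwise rescale to $r=1$ and divide $E$ into cells $K$ of size $\ell$. Let $\Gamma_K$ be the integral of $\Gamma(z,\cdot)$ over $\pi^{-1}K$.

The contribution of $K$ is centred and $\prec\Gamma_K$, and these contributions form boundedly many independent families. By (2.4),
$$
\Gamma_K\prec\ell^{\mathfrak d}(\ell+y)^{2-\mathfrak d}e^{-c_0y},\qquad y=\operatorname{dist}(\pi z,K).
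$$
Hence $\sum_K\Gamma_K^2\prec\ell^{\mathfrak d}+\ell^4$. The Marcinkiewicz–Zygmund inequality gives (3.1).

**Step 2:** *(The first order)* The pieces with $\ell\ge r$ contribute at most $r^2\sum_{\ell\ge r}(1+|\vartheta_\ell|)\ell^{\alpha-2}\lesssim r^\alpha$ to $\psi_r^1$. For $\ell<r$ we have $|\vartheta_\ell|\le1$, and there are $\prec1$ such pieces. After rescaling to $r=1$, it remains to show that $\Gamma(\sigma(\phi)\xi_\ell)(z)\prec1$. For $\mathfrak d\ge4$ this follows from Step 1.

Let $\mathfrak d\in\{2,3\}$. Put $\mathsf g=\Gamma(z,\cdot)\sigma(\phi)1_Q$, and let $\bar{\mathsf g}$ be its integral over the fibres of $\pi$. Since $\int K_\ell=0$, the standard deviation of our Gaussian variable is at most
$$
\|K_\ell\|_{L^1}\sup_{|e|\le C\ell}\|\bar{\mathsf g}(\cdot+e)-\bar{\mathsf g}\|_{L^2(E)} .
$$
Put $\tau=t-t'$ and $\varsigma=\min(\sqrt\tau,\hat r(t'))$. The function $\Gamma(z,\cdot)$ solves the adjoint equation away from $z$. If $\varsigma\gg\ell$, interior estimates therefore bound the increment of $\mathsf g$ at $z'$ by
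$$
\min\big(1,\ \ell/\varsigma+\ell/s(x')\big)
$$
times the right-hand side of (2.4). Its $L^2$-norm in $x'$ is thus $\lesssim\tau^{-d/4}e^{-c_0\tau}(\ell/\varsigma)^{1/2}$. The remaining times have measure $O(\ell^2)$, and there we use $\|\mathsf g(t',\cdot)\|_{L^2}\lesssim\tau^{-d/4}$.

Now take the $L^2$-norm in time for space-time noise ($d=1$), and the $L^1$-norm in time for spatial noise ($d=2,3$). In each case the supremum above is $\prec\ell^{1/2}$. Since $\|K_\ell\|_{L^1}\lesssim\ell^{\alpha-2+\mathfrak d/2}$, the standard deviation is $\prec\ell^{\alpha+(\mathfrak d-3)/2}$. This is at most one by (2.1).

From now on $k\ge2$, and the proposition is known for all lower orders.

**Step 3:** *(The flow equation)* We differentiate the formal solution $\psi$ of (2.5) in two ways. The series $r\partial_r\psi$ solves the problem linearised at $\phi+\psi$, with mass $M_r$, source $-\dot M_r\psi$, and zero initial and boundary data. For $\chi=G_rF$, the series $\chi+\partial_\phi\psi[\chi]$ solves the same problem with source $F$. Formal solutions are unique, so
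$$
r\partial_r\psi^k_r=-G_r\dot M_r\psi^k_r+q_r,\qquad q_r=-\sum_{j=1}^{k-1}\partial_\phi\psi^j_r\big[G_r\dot M_r\psi_r^{k-j}\big].
$$
Since $r\partial_rG_r=-G_r\dot M_rG_r$, the propagator of the linear part is $\mathcal T_{r,\rho}=1+G_r(M_\rho-M_r)$. It satisfies $\mathcal T_{r,\rho}G_\rho=G_r$.

We integrate from $\rho=\varepsilon$. At this one scale we redefine $q_\varepsilon=G_\varepsilon(F_k,J_k)$, in the notation of (2.6). Let $\mu$ be the sum of the unit mass at $\varepsilon$ and the measure $d\rho/\rho$ on $(\varepsilon,1]$. Its total mass is $\prec1$. With $Z_\rho=P_\rho q_\rho$ we obtain
$$
\psi^k_r=\int_{[\varepsilon,r]}\big(q_\rho-G_rM_rq_\rho+\rho^{-2}G_rZ_\rho\big)\,\mu(d\rho)-G_r\big(h_k(\phi),H_k(\phi,n)\big). \tag{3.2}
$$
Both $q_\rho$ and $Z_\rho$ are expressions of order $k$ at scale $\rho$, and they contain only counterterms of lower order.

**Step 4:** *(The contribution of one scale)* We claim that, for configurations of sufficiently small size at scale $\rho$,
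$$
q_\rho(z)\prec\rho^{k\alpha},\qquad Z_\rho(z)\prec\rho^{k\alpha}. \tag{3.3}
$$
For $\rho=\varepsilon$ this is (2.8). For $\rho>\varepsilon$, let $\dot M_\rho(\cdot,y)$ be the kernel of $\dot M_\rho$, and put $\chi_y=G_\rho\dot M_\rho(\cdot,y)$. Then
$$
q_\rho(z)=-\sum_{j=1}^{k-1}\int_Q\partial_\phi\psi^j_\rho[\chi_y](z)\,\psi_\rho^{k-j}(y)\,dy .
$$
The directions $\chi_y$ are deterministic. By (2.3) they satisfy $\|\chi_y\|_\rho\lesssim\rho^{-d-2}$ and decay exponentially away from $y$. Hence the region $|y-z|\ge\Lambda\rho$ is negligible by Lemma 2. On the remaining region, the induction hypothesis, Lemma 3 i) and Hölder's inequality give (3.3).

In particular Lemma 3 applies to $Z_\rho$. If $\delta_k$ is small, then (3.3) is available for all $\rho\in[\varepsilon,r]$. By Lemma 1 ii), the first two terms under the integral in (3.2) are then $\prec r^{k\alpha}$.

**Step 5:** *(The counterterms)* Consider the configurations of Definition 3. By causality and translation invariance, $\mathbb EZ_\rho$ is a constant $\bar m_\rho(c)$ in the whole space. In the half-space it has the form
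$$
\mathbb EZ_\rho(t,-sn)=\bar m_\rho(c)+m_\rho(s,c,n).
$$
By Lemma 3 ii), the functions $\bar m_\rho$, $m_\rho$ and all their derivatives in $(c,n)$ are $\prec\rho^{k\alpha}$. For $s\ge\Lambda\rho$, Lemma 2 ii) bounds $m_\rho$ by $e^{-c_0s/\rho}$ times a negligible factor. By interpolation the same holds for its derivatives in $(c,n)$.

Write $a_{nn}=n\cdot a(c)n$ and define
$$
\mathsf h_\rho(c)=\frac{\bar m_\rho(c)}{\rho^2},\qquad\mathsf H_\rho(c,n)=\frac{\iota}{\rho^2a_{nn}}\int_0^\infty m_\rho(s,c,n)\,ds .
$$
Together with their derivatives, these are $\prec\rho^{k\alpha-2}$ and $\prec\rho^{k\alpha-1}$ respectively. We claim that Definition 3 is equivalent to
$$
h_k=\int\mathsf h_\rho\,\mu(d\rho)\quad(k\alpha\le2),\qquad H_k=\int\mathsf H_\rho\,\mu(d\rho)\quad(k\alpha\le1). \tag{3.4}
$$

Take expectations in (3.2) with $r=1$. In the whole space $G_1$ and $P_1$ preserve constants. Therefore $\mathbb E\psi^k_1=\int\mathsf h_\rho\,d\mu-h_k$, which gives the first formula.

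In the half-space, the function $U=\mathbb E\psi_1^k-\int\mathbb Eq_\rho\,d\mu$ depends only on $s$. In case (O), with the above $h_k$, it solves
$$
-a_{nn}U''+\mathbb EP_1\psi^k_1=\int\rho^{-2}m_\rho\,\mu(d\rho),\qquad U'(0)=H_k .
$$
By locality, $\mathbb EP_1\psi_1^k$ decays exponentially and $U'\to0$ as $s\to\infty$. Integration in $s$ gives the second formula. This proves (3.4) and hence (2.7).

For every $k\ge2$ we obtain, together with all derivatives,
$$
h_k-\int_{[\varepsilon,r]}\mathsf h_\rho\,d\mu\prec r^{k\alpha-2},\qquad H_k-\int_{[\varepsilon,r]}\mathsf H_\rho\,d\mu\prec r^{k\alpha-1}.
$$
Indeed, where (3.4) applies, these are integrals over $\rho>r$ of a nonpositive power. Otherwise they are integrals over $\rho\le r$ of a positive power. By (2.3) they contribute $\prec r^{k\alpha}$ to (3.2). It remains to prove, for each $\rho\in[\varepsilon,r]$,
$$
\rho^{-2}G_r(Z_\rho-\mathbb EZ_\rho)\prec r^{k\alpha}, \tag{3.5}
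$$
$$
G_r^0\big(\rho^{-2}\mathbb EZ_\rho-\mathsf h_\rho(\phi),\,-\mathsf H_\rho(\phi,n)\big)\prec r^{k\alpha}. \tag{3.6}
$$
In (3.6) we have used Lemma 1 ii) to replace $G_r$ by $G_r^0$.

**Step 6:** *(Fluctuations)* For dyadic $\ell\in[\rho,1]$, let $Z^\ell$ be $Z_\rho$ with $\vartheta_{\ell'}$ replaced by $-1$ for all $\ell'>\ell$. This removes the noise above scale $\ell$ and keeps $|\vartheta|_\rho$ bounded. Write $Z_\rho=\sum_\ell\Delta^\ell$, where $\Delta^\ell=Z^\ell-Z^{\ell/2}$, except that $\Delta^\ell=Z^\ell$ for the smallest $\ell$.

Put $\ell_r=\min(\ell,r)$. By Lemma 3 i),
$$
\Delta^\ell(z)\prec\rho^{k\alpha}(1+|\vartheta_\ell|)(\rho/\ell)^{2-\alpha}\lesssim\rho^{k\alpha}(\rho/\ell_r)^{2-\alpha}.
$$
Cutting off the noise outside $B(z,\Lambda\rho)$ changes $\Delta^\ell(z)$ negligibly. After this change it depends only on $W$ in $B(\pi z,C\Lambda\ell)$. Thus (3.1) yields
$$
\rho^{-2}G_r(\Delta^\ell-\mathbb E\Delta^\ell)\prec\rho^{k\alpha}\Big(\frac r\rho\Big)^2\Big(\frac\rho{\ell_r}\Big)^{2-\alpha}\Big(\frac{\ell_r}r\Big)^\gamma .
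$$
The right-hand side is largest at $\ell_r=\rho$ or at $\ell_r=r$. It is therefore at most $\rho^{k\alpha}(r/\rho)^{\max(2-\gamma,\alpha)}\le r^{k\alpha}$. Summing over $\ell$ proves (3.5).

**Step 7:** *(Freezing the mean)* If $\rho\ge r\Lambda^{-2/\beta}$, then (3.6) follows directly from Lemma 1 iii). We assume the opposite and put $l=\Lambda\rho$.

Fix $z$ with $\hat r\ge8l$, and put $c=\phi(z)$. Let $\zeta$ be a cut-off for $B(z,l)$ in $B(z,2l)$ that is even about $x$, and put $\chi=\zeta(\phi-c)$. Then
$$
\|\chi\|_\rho\lesssim\Lambda\rho w/\hat r\le\Lambda(\rho/r)^\beta\le\Lambda^{-1}.
$$
Replacing $\phi$ by $c+\chi$ changes $\mathbb EZ_\rho(z)$ negligibly. By Lemma 3 i), replacing $\vartheta$ by zero changes it by $\prec\rho^{k\alpha}(\rho/r)^{2-\alpha}$.

Suppose first that $s(x)>2l$. By locality we may replace $Q$ by $(-\infty,T]\times\mathbb R^d$. We expand around the constant $c$, using Lemma 3 i). The quadratic remainder is $\prec\rho^{k\alpha}\rho^2w/\hat r^2$.

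In the linear term, $\chi$ differs from the odd function $\zeta\,\nabla\phi(z)\cdot(\,\cdot-x)$ by $\prec\rho^2w/\hat r^2$ in $X^2_\rho$. The odd function contributes nothing, because the equation, the mass and the law of the noise are invariant under reflection through $x$. Hence
$$
\mathbb EZ_\rho(z)-\bar m_\rho(\phi(z))\prec\rho^{k\alpha}\big(\rho^2w/\hat r^2+(\rho/r)^{2-\alpha}\big). \tag{3.7}
$$

Suppose next that $s(x)\le2l$. Let $n(x)=-\nabla s(x)$ be the normal at the nearest boundary point. Removing $\chi$ costs $\prec\rho^{k\alpha}\rho w/\hat r$. Take the nearest boundary point as the origin, represent $\partial D$ as a graph over its tangent plane, and cut off the graph function at distance $Cl$. This gives a function $f$ whose norm at scale $\rho$, in the sense of Lemma 3 ii), is $\lesssim l/r$.

By locality we may replace $Q$ by the product of $(-\infty,T]$ with the subgraph of $f$. By Lemma 3 ii), replacing $f$ by zero then costs $\prec\rho^{k\alpha}\rho/r$. Since $(\rho/r)^{2-\alpha}\le\rho/r\le\rho w/\hat r$, we find
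$$
\mathbb EZ_\rho(z)-\bar m_\rho(\phi(z))-m_\rho(s(x),\phi(z),n(x))\prec\rho^{k\alpha}\rho w/\hat r . \tag{3.8}
$$

**Step 8:** *(The boundary layer)* Define the layer with frozen coefficients by
$$
V(s,c,n)=-\frac1{\rho^2a_{nn}}\int_s^\infty(s'-s)\,m_\rho(s',c,n)\,ds' .
$$
It satisfies $-a_{nn}\partial_s^2V=\rho^{-2}m_\rho$. In case (O) it also satisfies $\partial_sV|_{s=0}=\mathsf H_\rho$. By Step 5, the functions $V$, $\rho\partial_sV$ and their derivatives in $(c,n)$ are $\prec\rho^{k\alpha}$, and they are negligible for $s\ge l$.

Our ansatz is
$$
v(z)=\zeta_0(s(x)/l)\,V(s(x),\phi(z),n(x)),
$$
where $\zeta_0$ is a cut-off for $[0,2]$ in $[0,3]$. Recall that
$$
|\nabla\phi|+|\nabla n|\lesssim w/\hat r,\qquad|\partial_t\phi|+|\nabla^2\phi|+|\nabla^2n|+r^{-2}\lesssim w/\hat r^2 .
$$
The term of $(\mathcal L+r^{-2})v$ in which two $s$-derivatives fall on $V$ equals $\zeta_0\rho^{-2}m_\rho$. All other terms are supported in $\{s\le3l\}$ and are $\prec\rho^{k\alpha}\big(w/(\rho\hat r)+w/\hat r^2\big)$. In case (O) we have $\nu\cdot\nabla s=-1$ on the boundary, so $Bv+\mathsf H_\rho\prec\rho^{k\alpha}w/\hat r$.

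Let $e$ be the left-hand side of (3.6) minus $v$. Its initial and boundary data are those allowed in Lemma 1 iii), up to a factor $\prec\rho^{k\alpha}$. We use (3.7) and (3.8) where $\hat r\ge8l$, and (3.3) elsewhere. This gives
$$
(\mathcal L+r^{-2})e\prec\rho^{k\alpha}\Big(\frac{1_{\hat r<8l}}{\rho^2}+\frac w{\hat r^2}+\frac{w\,1_{s\le3l}}{\rho\hat r}+\frac{(r/\rho)^\alpha}{r^2}\Big).
$$

We apply $\Gamma$ to the four terms in the bracket and use (2.4). The first gives $\prec1$, because it is supported in $t\le64l^2$. The second gives $\lesssim1$, because $\beta>0$.

For the third, the Gaussian at time lag $\tau$ gives the set $\{s\le3l\}$ a mass $\lesssim l/\sqrt\tau+l/r$. Integration in time then gives $\lesssim l/\rho\prec1$. The fourth term gives $\lesssim(r/\rho)^\alpha$.

Thus $e\prec\rho^{k\alpha}(r/\rho)^\alpha\le r^{k\alpha}$. Since $v\prec\rho^{k\alpha}$, this proves (3.6) and closes the induction. ∎

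## 4 Argument for Proposition 2: Resummation

We may assume that $r_0$ is small. Fix $\alpha''\in(\alpha',\alpha)$. We write $\psi^{k,\varepsilon}_r$ for the coefficients belonging to $\xi^\varepsilon$.

**Step 1:** *(Uniformity in the background)* Let $A$ be arbitrary for now. We claim that, for any $(\alpha,\varepsilon)$-noise with $\varepsilon\ge r^{2A}$ and any $j$,
$$
\|\psi^k_r\|_{C^j}\prec r^{k\alpha}. \tag{4.1}
$$
In this regime the loss in $\prec$ is an arbitrarily small power of $r$, and (2.8) is a fixed power of $r$.

Fix $z$, and let $\zeta$ be a cut-off for $B(z,r\log^2r)$. Given $\phi\in\mathcal A_r$, choose $c\in r\mathbb Z$ nearest to $(\phi-\phi_0)(z)$, and put $\chi=\zeta(\phi-\phi_0-c)$. Consider a derivative of $\psi^k_r(z)$ of order at most $j$. By Lemma 2 ii), we may replace $\phi$ by $\phi_0+c+\chi$ and multiply the directions by $\zeta$, at a negligible cost.

Since $\phi-\phi_0$ vanishes for $t\le\eta^2r^2$, the unweighted $C^N$-norm of $\chi$ at scale $r$ is $\prec r^{\beta/2}$. Extend $\chi$ to $\mathbb R^{1+d}$ and expand it in a Fourier series on a box around its support. As $N=2d+10$, we obtain
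$$
\chi=\sum_{i\in\mathbb Z^{1+d}}\hat\chi_i\,e_i,\qquad\hat\chi_i\prec r^{\beta/2}(1+|i|)^{-d-2}.
$$
Here the $e_i$ are deterministic cut-off Fourier modes, normalised in $X^2_r$. The directions have such expansions without the factor $r^{\beta/2}$.

Now apply Taylor's formula around $\phi_0+c$. By (2.8), the remainder is $\prec r^{k\alpha}$, uniformly in $\phi$, once the order is large enough. Up to logarithms, each Taylor term is bounded by a variable of the form
$$
\sum_{i_1,\dots,i_m}\ \prod_{l=1}^m(1+|i_l|)^{-d-2}\,\big|\partial^m_\phi\psi^k_r(\phi_0+c)[e_{i_1},\dots,e_{i_m}](z)\big| .
$$
This variable depends on $\phi$ only through $c$. It is $\prec r^{k\alpha}$ by Proposition 1 and Lemma 3 i).

There are $O(r^{-3})$ values of $c$. By (2.8), it is enough to let $z$ run through a grid with polynomially many points. A maximum over polynomially many variables preserves $\prec$, so (4.1) follows.

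**Step 2:** *(Two regularisations)* Apply (4.1) to the noise (2.2). By induction in (2.6) and Definition 3, the quantities $h_k$, $H_k$ and $\psi^k_r$ are polynomials in $\theta$ of degree at most $k$.

The counterterms depend on the noise only through its law and through the integer parts of $1/\alpha$ and $2/\alpha$. Hence $\theta=0$ gives $\psi_r^{k,\varepsilon'}$, and $\theta=\varepsilon^{\kappa_0}$ gives $\psi_r^{k,\varepsilon}$. Lagrange interpolation at $k+1$ fixed points yields
$$
\|\psi^{k,\varepsilon}_r-\psi_r^{k,\varepsilon'}\|_{C^j}\prec\varepsilon^{\kappa_0}\qquad\text{for }r^{2A}\le\varepsilon'\le\varepsilon . \tag{4.2}
$$

At the deterministic background $\phi_0$, only the grid in $z$ is needed. There the corresponding bound in $L^\infty(Q)$ holds for all $\varepsilon/2\le\varepsilon'\le\varepsilon$. Summing over dyadic values gives
$$
\big\|\,\|\psi^{1,r^A}_r(\phi_0)-\psi_r^{1,\varepsilon}(\phi_0)\|\,\big\|_{L^p(\mathbb P)}\lesssim r^{A\kappa_0/2}\qquad\text{for }\varepsilon\le r^A . \tag{4.3}
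$$

**Step 3:** *(Changing the scale)* Since $[\phi]_r\lesssim L^{-\beta}[\phi]_{Lr}$, we can fix $L\ge2$ so that $[\phi]_r\le\frac12r^{\beta/2}$ on $\mathcal A_{Lr}$. For $\phi\in\mathcal A_{Lr}$ and small $v\in L^\infty$, consider
$$
\begin{aligned}
&\mathcal N(\phi+\chi)-\mathcal N(\phi)+M_{Lr}\chi=(M_r-M_{Lr})v,\\
&\mathcal B(\phi+\chi)=\mathcal B(\phi),\qquad\chi(0)=0 .
\end{aligned}\tag{4.4}
$$
Lemma 1 and the implicit function theorem give a solution $\chi=\mathcal S(\phi,v)\in X^N_r$. The map $\mathcal S$ is smooth, with derivatives bounded uniformly in $r$, and $\mathcal S(\phi,0)=0$. By uniqueness, $\chi=0$ for $t\le\eta^2r^2$.

Let $F:\mathcal A_r\to L^\infty$ satisfy $\|F\|_{C^1}\le r^{\alpha'}$. The map $\chi\mapsto\mathcal S(\phi,F(\phi+\chi))$ is a contraction on a ball of radius $Cr^{\alpha'}<\frac12r^{\beta/2}$. With its fixed point $\chi$ we define
$$
\mathcal RF(\phi)=\chi+F(\phi+\chi),\qquad\phi\in\mathcal A_{Lr}.
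$$
Adding (4.4) to the corrector problem with background $\phi+\chi$ gives the corrector problem at scale $Lr$. Thus $\psi_{Lr}=\mathcal R\psi_r$ whenever $\|\psi_r\|_{C^1}\le r^{\alpha'}$.

Subtracting two fixed point equations, and then their derivatives, gives
$$
\|\mathcal RF-\mathcal RF'\|_{C^j}\le C_L\|F-F'\|_{C^j},\qquad j=0,1 . \tag{4.5}
$$
For $j=1$ we assume here that $\|F'\|_{C^2}\le1$.

We now choose $m\ge2$, then $\bar k$ and $A$, so that
$$
L^{m-1}\ge C_L,\qquad(\bar k+1)\alpha''\ge m+1,\qquad A\kappa_0\ge m+3 .
$$

**Step 4:** *(The good event)* Put $\Pi^\varepsilon_r=\sum_{k\le\bar k}\psi_r^{k,\varepsilon}$ and $\varepsilon(r)=\max(\varepsilon,r^A)$. Consider the event that, for all $r\le r_0$ and $k\le\bar k$,
$$
\begin{gathered}
\|\psi_r^{k,\varepsilon(r)}\|_{C^{\bar k+2}}\le r^{k\alpha''},\qquad\|\Pi_r^{\varepsilon(r)}-\Pi_r^{\varepsilon(r/L)}\|_{C^1}\le r^{m+1},\\
\|\psi_r^{1,\varepsilon(r)}(\phi_0)-\psi_r^{1,\varepsilon}(\phi_0)\|\le r^2 .
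\end{gathered}
$$
The two differences vanish unless $\varepsilon(r)=r^A$. By (4.1)–(4.3) and Markov's inequality, the event has probability at least $1-Cr_0$.

On this event put $F_\lambda=\sum_{k\le\bar k}\lambda^k\psi_r^{k,\varepsilon(r)}$. By the computation of Step 3, $\mathcal RF_\lambda$ solves (2.5) at scale $Lr$ up to $O(\lambda^{\bar k+1})$. Its first $\bar k$ Taylor coefficients are therefore $\psi_{Lr}^{k,\varepsilon(r)}$.

As a function of $(\lambda r^{\alpha''},\phi)$ with $|\lambda|\le1$, the map $F_\lambda$ is bounded in $C^{\bar k+2}$. Hence so is $\mathcal RF_\lambda$. Taylor's formula gives
$$
\|\mathcal R\Pi_r^{\varepsilon(r)}-\Pi_{Lr}^{\varepsilon(r)}\|_{C^1}\lesssim r^{m+1}. \tag{4.6}
$$

**Step 5:** *(Induction over scales)* We claim that, on the good event, $\psi_r$ exists and
$$
\|\psi_r-\Pi_r^{\varepsilon(r)}\|_{C^1}\le r^m\qquad\text{for all }r\le r_0 . \tag{4.7}
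$$

Fix $\varepsilon$ and the realisation, and rewrite (2.5) in terms of $\tilde\lambda=\lambda r^\alpha$. Its data $r^{-\alpha}\xi^\varepsilon$, $r^{-k\alpha}h_k$ and $r^{-k\alpha}H_k$ have norms $\langle\cdot,\cdot\rangle_z$ that stay bounded as $r\to0$, by the restrictions on $k$ in Definition 3. The implicit function theorem in $X^2_r$ therefore gives a solution with uniformly bounded derivatives in $(\tilde\lambda,\phi)$, for $|\tilde\lambda|$ below a threshold independent of $r$.

By Taylor's formula, the left-hand side of (4.7) is $O(r^{(\bar k+1)\alpha})$ as $r\to0$. So (4.7) holds below some scale, which may depend on $\varepsilon$ and the realisation.

If (4.7) holds at $r\le r_0/L$, then $\|\psi_r\|_{C^1}\le r^{\alpha'}$, so $\psi_{Lr}=\mathcal R\psi_r$ exists. By (4.5), (4.6) and the definition of the event,
$$
\|\psi_{Lr}-\Pi_{Lr}^{\varepsilon(Lr)}\|_{C^1}\le L^{m-1}r^m+Cr^{m+1}\le(Lr)^m .
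$$
This proves (4.7), and (2.11) follows.

For ii), note that $\varepsilon(r_1)=\varepsilon'(r_1)=r_1^A$. By (4.2), the maps $\Pi_{r_1}^{r_1^A}$ for the two mollifiers differ by at most $r_1^m$, outside a set of probability $Cr_1$. Hence (4.7) gives $\|\psi_{r_1}-\psi'_{r_1}\|_{C^0}\le3r_1^m$. Iterating (4.5) with $j=0$, we obtain
$$
\|\psi_r-\psi'_r\|_{C^0}\le3r_1^m(r/r_1)^{m-1}\le3r_1 . \qquad∎
$$

## 5 Proof of Theorem 1: The global problem

Fix $\alpha'\in(0,\alpha)$ and put $A_0=\|u_0\|+\|g\|$. Constants may now depend on the data $u_0$ and $g$.

**Step 1:** *(Classical estimates)* We use the classical theory of scalar uniformly parabolic equations with quadratic gradient growth [LSU, Ch. V], [Li, Chs. XI–XIII], in the following form. Let $F$ be smooth on $\bar Q$, and let $R\le1$ satisfy $R^2\|F\|\le1$. Then
$$
\mathcal N(\phi)=F,\qquad\mathcal B(\phi)=g,\qquad\phi(0)=u_0 \tag{5.1}
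$$
has a solution that is smooth for $t>0$. It has these properties:

- For $t,t'\le2R^2$ we have $|\phi(z)-\phi(z')|\le C(|z-z'|/R)^{\gamma_0}$, where $C$ and $\gamma_0\in(0,1)$ do not depend on $F$ or $R$.
- If $|\phi|\le A_1$ up to time $T'$, then $|\phi(z)-\phi(z')|\le C(A_1)|z-z'|/R$ for $R^2/2\le t,t'\le T'$.
- Up to time $T'$ we then have the local Schauder estimate
$$
|\phi-\phi(z)|_{N,z}\le C(A_1)\big(\operatorname{osc}\phi+\hat r^2|F|_{N-2}+\hat r\big),
$$
provided the term with $F$ is at most one. The right-hand side is taken over $B(z,3\hat r/4)$.

Put $\beta=\gamma_0\alpha'/2$. If $F=M_rv$ with $\|v\|\le r^{\alpha'}$ and $r$ is small, we may take $R=r^{1-\alpha'/2}$. Since $(\hat r/R)^{\gamma_0}\le wr^\beta$, the three estimates give
$$
|\phi|\le A_1\text{ up to time }T'\quad\Longrightarrow\quad[\phi]_r\le C(A_1)r^\beta\text{ up to time }T'. \tag{5.2}
$$
In particular, the noise-free solution $\phi_0$ satisfies the hypothesis of Proposition 2 for small $r_0$.

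**Step 2:** *(A uniform bound)* For small $r_0$, the functions $\phi^\pm=\pm(A_0+r_0^{\alpha'-2}t)$ also satisfy that hypothesis, each in the role of $\phi_0$. We work on the intersection of the three events for $\phi_0$, $\phi^+$ and $\phi^-$. It has probability at least $1-3Cr_0$.

By (2.11) we have $|M_{r_0}\psi_{r_0}(\phi^\pm)|\le r_0^{\alpha'-2}=\pm\mathcal N(\phi^\pm)$. Therefore (2.5) shows that $\phi^++\psi_{r_0}(\phi^+)$ is a supersolution of (2.9), and $\phi^-+\psi_{r_0}(\phi^-)$ is a subsolution. By comparison, every solution of (2.9) on an initial time interval satisfies
$$
|u^\varepsilon|\le r_0^{-2}+1 . \tag{5.3}
$$

**Step 3:** *(The effective equation)* Put $A_1=r_0^{-2}+3$. Choose a deterministic scale $r\le r_0$ with $A_1<r^{-2}$ and with $C(A_1)r^\beta$ much smaller than $r^{\beta/2}$. Put $\tau=\eta^2r^2$.

We look for $\phi\in\mathcal A_r$ solving (5.1) with
$$
F=M_r\psi_r(\phi). \tag{5.4}
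$$
By (2.5), the function $u^\varepsilon=\phi+\psi_r(\phi)$ then solves (2.9).

For $T'\ge2\tau$, define the *stopped* function $\phi^{T'}(t,x)=\phi(\mathsf t(t),x)$. Here $\mathsf t$ is nondecreasing and smooth on the scale $\tau$. It equals $t$ for $t\le T'-\tau/2$, and is a constant not exceeding $T'$ for $t\ge T'$. The norms of $\phi^{T'}$ on $Q$ are bounded by a constant times those of $\phi$ up to time $T'$.

We prove the following by induction on $T'=2\tau,\frac52\tau,3\tau,\dots$: there is $\tilde\phi\in\mathcal A_r$ such that the solution $\phi$ of (5.1) with $F=M_r\psi_r(\tilde\phi)$ agrees with $\tilde\phi$ up to time $T'-\tau$.

For $T'=2\tau$ we take $\tilde\phi=\phi_0$, since $F$ vanishes up to time $\tau$. Suppose the assertion holds for $T'$. Then $\tilde\phi+\psi_r(\tilde\phi)$ solves (2.9) up to time $T'-\tau$. By (5.3), $|\phi|\le A_1-1$ up to that time. Since $\tau\|F\|\le1$, the maximum principle gives $|\phi|\le A_1$ up to time $T'$. Thus (5.2) applies, and $\phi^{T'}\in\mathcal A_r$.

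We now replace $\tilde\phi$ by $\phi^{T'}$. By causality and the delay in $M_r$, this changes neither $F$ nor $\phi$ up to time $T'$. The assertion follows for $T'+\tau/2$.

Once $T'\ge T$, the same reasoning shows that $\phi$ itself lies in $\mathcal A_r$, obeys (5.2) on $Q$, and satisfies (5.4). As $r_0$ is arbitrary, (2.9) is almost surely solvable on $[0,T]$.

**Step 4:** *(Convergence)* Let $\phi,\phi'$ be the backgrounds for $\varepsilon'\le\varepsilon$ and two mollifiers, with $\varepsilon$ so small that $r_1\le r$. We work on the event where Steps 2 and 3 apply to both, and where Proposition 2 ii) holds.

The difference $\phi-\phi'$ vanishes up to time $\tau$. After that it solves a linear parabolic problem with homogeneous boundary data and source $M_r(\psi_r(\phi)-\psi'_r(\phi'))$. The coefficients of this problem are controlled by (5.2).

Let $E(T')$ be the $X^N_r$-norm of $\phi-\phi'$ up to time $T'$. Proposition 2, applied to the stopped functions, gives
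$$
|\psi_r(\phi)-\psi_r'(\phi')|\le3r_1+CE(T')\qquad\text{up to time }T'-\tau/2 .
$$
Up to time $\tau$ the bound is simply $3r_1$. Linear Schauder estimates now give
$$
E(2\tau)\le C(r_0)r_1,\qquad E(T'+\tau/2)\le C(r_0)\big(r_1+E(T')\big).
$$
After finitely many steps we obtain $\|u^\varepsilon-u^{\varepsilon'}\|\le C(r_0)r_1$, outside an event of probability $C(r_0+r_1)$. Let first $\varepsilon\to0$, so that $r_1\to0$, and then $r_0\to0$. This shows that $u^\varepsilon$ is Cauchy in probability, with a limit independent of the mollifier, which proves i).

**Step 5:** *(Short times)* For any scale $r\le r_0$, the mass term vanishes when $t\le\eta^2r^2$. For these times uniqueness gives $u^\varepsilon=\phi_0+\psi_r(\phi_0)$ and $Y^\varepsilon=\psi^1_r(\phi_0)$. Given $t\le\eta^2r_0^2$, take the smallest scale $r$ with $t\le\eta^2r^2$. By (2.11),
$$
|u^\varepsilon-\phi_0-Y^\varepsilon|\le r^{2\alpha'}\lesssim t^{\alpha'} .
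$$
This holds for all such $t$ on an event of probability at least $1-Cr_0$, which proves ii). ∎

## Appendix A. Proofs of Lemmas 1–3: Linear theory and rough bounds

### A.1 Proof of Lemma 1

Rescale to $r=1$. We can write
$$
\mathcal L=\partial_t-a(\phi):\nabla^2+b_1\cdot\nabla+b_0,
$$
and in case (O) also $B=\nu(\phi,n)\cdot\nabla+\nu_0$. The leading coefficients are uniformly $\beta$-Hölder continuous, and
$$
|b_1|+|\nu_0|\lesssim\delta_0w/\hat r,\qquad|b_0|\lesssim\delta_0w/\hat r^2 . \tag{A.1}
$$
After dilation of $B(z,\hat r/2)$, the local Schauder and $W^{2,1}_p$ estimates of [LSU, Ch. IV] hold with uniform constants.

**Step 1:** *(Maximum principle)* Let $\mathsf e\ge0$ be smooth on $[0,\infty)$ and supported in $[0,1]$, with $\mathsf e(0)=1$ and $\mathsf e'(0)=-1$. Put $\omega=w\,\mathsf e(s/\hat r)$. On the boundary, $\omega=w$ and $\nu\cdot\nabla\omega=w/\hat r$. Moreover
$$
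|\nabla\omega|\lesssim w/\hat r,\qquad|\partial_t\omega|+|\nabla^2\omega|\lesssim w/\hat r^2 .
$$
The substitution $v=e^{C\delta_0\omega}\tilde v$ makes $\nu_0$ nonnegative and preserves (A.1). Since $\int_{t'}^tw/\hat r^2\le2/\beta+t-t'$, the maximum principle holds. For small $\delta_0$ it shows that the Green function of $\mathcal L+1$ satisfies
$$
\Gamma\ge0,\qquad\int_D\Gamma(z,z')\,dx'\le2e^{-\tau/2}. \tag{A.2}
$$

On a bounded cylinder the maximum principle needs no smallness. The difference of a sub- and a supersolution of (2.9) in $X^2_1$ satisfies linear inequalities with coefficients as in (A.1), with $\delta_0$ replaced by a finite constant. This proves the comparison principle used in Section 2.4.

**Step 2:** *(The kernel)* We use the following classical result. For uniformly parabolic Dirichlet or oblique problems with Hölder continuous coefficients in a uniformly smooth domain, the Green function $\Gamma_0$ satisfies
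$$
|\nabla_x^j\Gamma_0(z,z')|\lesssim\tau^{-(d+j)/2}e^{-c_0|x-x'|^2/\tau},\qquad j=0,1,\quad\tau\le1 .
$$
See [LSU, §IV.16] for (D), and [GS, GM] for (O). We apply this to the leading parts of $\mathcal L$ and $B$.

By (A.1) and $\hat r(t)\ge\sqrt\tau$, the kernel $(b_1\cdot\nabla+b_0+1)\Gamma_0$ is bounded by $\tau^{\beta/2-1}$ times a Gaussian. Levi's series therefore converges and gives (2.4) for $\tau\le1$ when $\nu_0=0$. The general case follows from the substitution of Step 1 and comparison.

For $\tau\ge1$, the semigroup property gives a Gaussian bound with a factor $e^{C\tau}$. Together with (A.2) it also gives $\Gamma\lesssim e^{-\tau/2}$. A suitable geometric mean of these two bounds is (2.4).

**Step 3:** *(The operator $G^0_1$)* By (2.4) we have $\Gamma(w/\hat r^2)\lesssim w$. For suitable constants, the function
$$
1+\Gamma|F|+C\omega+C'\,\Gamma(w/\hat r^2)
$$
is a barrier for the problem in iii). This proves iii).

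Let $\mathsf E$ be a smooth version of $e^{c_0|\cdot-z|}$, with $c_0$ small. If $\langle F,J\rangle\le\mathsf E$, the barrier $C\omega\mathsf E+C'\Gamma(\mathsf Ew/\hat r^2)$ gives $|v|\lesssim w\mathsf E$. Local Schauder estimates then give (2.3) for $G^0_1$. Existence follows by cutting off the data near $t=0$ and at infinity. Uniqueness follows from the maximum principle.

**Step 4:** *(The delayed mass)* By (A.2) and the local $W^{2,1}_p$ estimates, the function $\Gamma F$, extended by zero to $t\le0$ when $I=(0,T]$, is Lipschitz in the parabolic metric with constant $C\|F\|$. Here $C$ does not depend on $\beta$ or $N$. Hence
$$
\|(1-P_1)\Gamma F\|\le C\eta\|F\| .
$$
We fix $\eta$ so that this operator norm is at most $\frac14$. For small $c_0$, the norm is at most $\frac12$ in the spaces with weight $\mathsf E$.

The problem in i) is equivalent to $v=G^0_1(F,J)+\Gamma(1-P_1)v$. It is therefore uniquely solved by
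$$
v=(1+S_1)G_1^0(F,J),\qquad S_1=\Gamma\sum_{j\ge0}\big((1-P_1)\Gamma\big)^j(1-P_1).
$$
This gives ii), causality, and $|v|\lesssim w\mathsf E$. Since $P_1v$ is smooth, Schauder estimates for $\mathcal Lv=F-P_1v$ give (2.3). ∎

### A.2 Proof of Lemma 2

*i)* Put
$$
\Theta=\sup_{z'}(1+|z'-z|/r)^{-1}\langle\xi[\vartheta],0\rangle_{z'} .
$$
Definition 1 gives $\|\partial^j\xi_\ell(z')\|_{L^p(\mathbb P)}\lesssim\ell^{\alpha-2-|j|}$. Sobolev embedding on cells of size $\ell$, and summation of high moments over the cells, yield
$$
\Theta\prec r^2\sum_\ell(1+|\vartheta_\ell|)\ell^{\alpha-2}(1+r/\ell)^{1/2}\lesssim r^\alpha(1+r/\varepsilon)^3 .
$$
By (2.7), the counterterms of order $j$ and their derivatives enter with norms $\prec r^{j\alpha}(1+r/\varepsilon)^2$.

The higher derivatives of $(\mathcal N,\mathcal B)$ are local multilinear maps, bounded from our function norms to $\langle\cdot,\cdot\rangle_{z'}$. Indeed, each of their terms contains a differentiated factor, which supplies the weight $w$. The operators $G_r$, $P_r$ and $G_r\dot M_r$ preserve polynomial growth.

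Induction over the construction of $Z$ now bounds $w^{-1}|Z|_{2,z'}$ by $(1+|z'-z|/r)^k$ times a polynomial in $\Theta$ and the counterterm norms. This polynomial is homogeneous of order $k$, which gives (2.8).

*ii)* We use the same induction, and may assume that $R$ is large. Only $G_r$ needs attention, since the other operations have range at most $r$.

Let $v,v'$ be the solutions in the two settings. Suppose that their data differ on $B(z,Rr)$ by at most $e^{-c_0R}$ times the bound from i). Let $\zeta$ be a cut-off for $B(z,Rr/2)$ in $B(z,3Rr/4)$. Then $\zeta(v-v')$ solves the linear problem of the first setting. Its data are exponentially small on $B(z,Rr/3)$ and obey the bound from i) elsewhere. By (2.3), $v-v'$ is exponentially small on $B(z,Rr/4)$.

There are finitely many such steps, so the claim follows after decreasing $c_0$. ∎

### A.3 Proof of Lemma 3

For a smooth Banach-valued function $\mathsf F$ on a fixed cube, the Landau–Kolmogorov inequality states that
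$$
\|\mathsf F\|_{C^j}\lesssim\|\mathsf F\|_{C^0}^{1-j/m}\|\mathsf F\|_{C^m}^{j/m},\qquad j\le m . \tag{A.3}
$$

*i)* Restrict $Z(z)$ to a small cube spanned by the given directions, and regard it as a function with values in $L^p(\mathbb P)$. Its supremum is $\prec r^{k\alpha}$ by assumption.

All its derivatives obey (2.8). A derivative in $\phi$ is an expression of the same order. A derivative in the direction $\vartheta'$ replaces one noise by $\sum_\ell\vartheta'_\ell\xi_\ell$, which obeys the bound on $\Theta$. Taking $m$ large in (A.3) proves the claim. Since $Z$ is a polynomial in $\vartheta$, the bounds extend from a small ball in $\vartheta$ to any bounded set.

*ii)* Pull the problem back to $\{x_d<0\}$ by the volume-preserving map $\Phi(x)=O(x',x_d+f(x'))$. The transformed differential operators, the normal and the kernel of $P_r$ depend smoothly on $(c,O,f)$, with bounded derivatives at scale $r$. By (2.3), so does the transformed operator $G_r$ on functions of polynomial growth. Derivatives of the counterterms are controlled by (2.7).

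Since $\Phi$ preserves volume, the transformed noise has the law of
$$
\sum_\ell\int K_\ell\big(t-t',\Phi(x)-\Phi(y)\big)\,W(dt',dy),
$$
with the time variables omitted for spatial noise. We compute the expectation in this representation. A derivative in $(O,f)$ puts one more spatial derivative on $K_\ell$ and produces a factor $O(|x-y|)=O(\ell)$. The differentiated noises therefore obey the same bound as $\Theta$.

Thus all derivatives of the expectation obey (2.8). The expectation itself is $\prec r^{k\alpha}$, because these configurations have small size. The claim follows from (A.3). ∎
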